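# Large-time asymptotics and $L^2$-eta and torsion forms without spectral assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Azzali, Goette and Schick computed the large-time limit of the Bismut–Lott heat operator in the $L^2$-setting. We strengthen their theorem to an asymptotic formula that holds in trace norm with all derivatives and whose remainder is always integrable against $dt/t$. Consequently, the $L^2$-eta form of the signature operator and the positive-degree $L^2$-torsion forms always exist and are smooth. They satisfy uniform bounds and are limits of the normalized forms of finite covers. This answers two questions of those authors, the approximation question for torsion in all positive degrees. We also extend the asymptotic formula to Riemannian foliations.

## 1. Introduction

### 1.1 Setting

We use the setting of [AGS]. Let $E\to B$ be a smooth fibre bundle with connected base and closed connected fibre $Z$ of dimension $n$. Let $\mathcal F\to E$ be a flat bundle of finitely generated Hilbert modules over a finite von Neumann algebra $(\mathcal A,\tau)$. Our estimates are local on $B$, so $(\mathcal A,\tau)$ may also be a locally constant family. Choose a horizontal distribution, a vertical metric and an admissible metric on $\mathcal F$.

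Let $d$ be the fibrewise differential and $N$ the fibrewise degree operator. The flat superconnection $d^E=d+\nabla+\iota_T$ and its adjoint give
$$
\mathbb A_t=\tfrac{\sqrt t}{2}(d+d^*)+\nabla^u+t^{-1/2}S,\qquad
\mathbb X_t=\sqrt t\,D+R_0+t^{-1/2}R_1,\qquad \mathbb A_t^2=-\mathbb X_t^2 .
$$
Here $D=\frac12(d^*-d)$, $\nabla^u=\frac12(\nabla+\nabla^*)$ and $R_0=\frac12(\nabla^*-\nabla)$. The one-form $R_0$ and the two-forms $R_1,S$ take values in bundle endomorphisms, and $R_0$ commutes with $N$. Let $P$ be the projection onto $\ker D$, and put
$$P_t=e^{tD^2},\qquad \theta(t)=\operatorname{Tr}(P_t-P).$$
The Novikov–Shubin invariants are *positive* if $\theta(t)=O(t^{-\alpha})$ for some $\alpha>0$. The fibre is of *determinant class* if $\int_1^\infty\theta(t)\,dt/t<\infty$.

Let $\Phi$ multiply $j$-forms by $(2\pi i)^{-j/2}$, let $\operatorname{Str}=\operatorname{Tr}((-1)^N\,\cdot\,)$, and let $h(z)=ze^{z^2}$. Put
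$$
\varphi(t)=\sqrt{2\pi i}\,\Phi\operatorname{Str}h(\mathbb X_t),\qquad
\varphi^\wedge(t)=\Phi\operatorname{Str}\big(\tfrac N2h'(\mathbb X_t)\big).
$$

In statements about eta forms, the fibres are oriented and $\mathcal F$ is a flat duality bundle, whose involution is parallel if $n$ is odd, as in [AGS, §3.3]. Flat unitary bundles are examples. Let $J$ be the chirality operator tensored with the involution of $\mathcal F$. Since $d^*=\pm JdJ$, the operator $J$ commutes with $D^2$. Let $\operatorname{Tr}_J$ apply $\operatorname{Tr}(J\,\cdot\,)$ to each coefficient of a form, and put
$$
p(t)=c_n\Phi\operatorname{Tr}_Je^{-\mathbb A_t^2},\qquad
\eta(t)=c_n(2\pi i)^{-1/2}\Phi\operatorname{Tr}_J\big(\dot{\mathbb A}_te^{-\mathbb A_t^2}\big).
$$
Here $c_n=1$ for even $n$. For odd $n$ it is the usual normalizing constant, whose value plays no role.

### 1.2 Previous results

The main theorem of [AGS, Theorem 4.1] states that, in trace norm,
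$$
\mathbb X_t^je^{\mathbb X_t^2}\longrightarrow P(R_0P)^je^{(R_0P)^2}\qquad(t\to\infty,\ j=0,1,2). \tag{1}
$$
The best results on derivatives and secondary invariants that I know of are the following.

* [AGS, §6] constructs the eta and torsion forms as *continuous* forms, with weak transgression formulas. It assumes either positive Novikov–Shubin invariants, or determinant class together with $L^2$-acyclicity. This improved on Gong–Rothenberg [GR], who also proved that $P$ is smooth.
* So and Su [SS] obtain Sobolev estimates and smoothness of the torsion form, assuming positive Novikov–Shubin invariants.
* For the degree-zero eta invariant, unconditional existence and a uniform bound are due to Cheeger–Gromov [CG]. For its approximation by finite covers, see Lück–Schick [LS].
* For Riemannian foliations, Benameur–Heitsch [BH1], improving [HL], identify the Chern characters of the index class and the index bundle. They assume transversely smooth spectral projections and Novikov–Shubin invariants greater than half the codimension. This bound is sharp for general Dirac operators [BHW].

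Question 6.10 of [AGS] asks whether the $L^2$-eta form exists with no extra condition. Remark 6.6 there asks whether the torsion forms of a tower of finite covers converge to the $L^2$-torsion form. An extension of (1) to foliations is anticipated in the introductions of [AGS] and [BH2], but [AGS] treats only fibre bundles.

### 1.3 New results

Let $U\subset B$ be a closed coordinate ball centred at $0$. Trivialize $E$ and the flat bundle $\mathcal F$ in the $U$-directions. Write $\|\cdot\|_{\ell,1}$ for the $C^\ell(U)$-norm formed with the trace norm. Let $\mu(I)=\operatorname{Tr}1_I(|D|)$ on the central fibre, and define
$$
\kappa(t)=t^{-1/2}+\int_{(0,1]}\frac{\sqrt t\,\lambda}{1+t\lambda^2}\,d\mu(\lambda),
$$
$$
\rho(t)=\int_t^\infty\kappa(s)\frac{ds}s=2t^{-1/2}+2\int_{(0,1]}\operatorname{arccot}(\sqrt t\,\lambda)\,d\mu(\lambda).
$$
Whatever the spectrum is, $\kappa\le\rho$, $\rho(t)\to0$, and
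$$
\int_1^\infty\kappa(t)\frac{dt}t\le2+\pi\mu((0,1])<\infty. \tag{2}
$$
Let $\mathcal E$ be the span of the functions $z^je^{cz^2}$ with $j\ge0$ and $c>0$. For $f\in\mathcal E$, the expressions $f(R_0P_t)$ and $f(R_0P)$ denote Taylor series, which terminate.

**Theorem A.** *For every $f\in\mathcal E$ and $\ell\geq 0$ there is $C$ such that, for $t\ge1$,*
$$
\|f(\mathbb X_t)-P_tf(R_0P_t)\|_{\ell,1}\le C\kappa(t),\qquad
\|f(\mathbb X_t)-Pf(R_0P)\|_{\ell,1}\le C\rho(t).
$$

The second estimate gives (1) with all derivatives. If $\theta(t)=O(t^{-\alpha})$ and $\alpha\ne\frac12$, the rate is $t^{-\min(\alpha,1/2)}$, independently of $\dim B$. The first estimate is the main point: keeping $P_t$ in place of $P$ makes the error integrable.

Fix $b_0\in B$, and let $\varphi_0^\wedge(t)$ be the value at $b_0$ of the degree-zero part of $\varphi^\wedge(t)$. Define
$$
\mathcal T=-\int_0^\infty\big(\varphi^\wedge(t)-\varphi_0^\wedge(t)\big)\frac{dt}t,\qquad
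\eta=\int_0^\infty\eta(t)\,dt. \tag{3}
$$
In positive degrees $\mathcal T$ is the usual torsion integral. In degree zero it is normalized to vanish at $b_0$.

**Theorem B.** *The integrals (3) converge absolutely in every $C^\ell$-norm on compact sets. The resulting smooth forms satisfy*
$$
d_B\mathcal T=\int_{E/B}e(TZ)\operatorname{ch}^\circ_\tau(\mathcal F)-\operatorname{ch}^\circ_\tau(H_{L^2}),\qquad
d_B\eta=\int_{E/B}\mathbb L(TZ)\,p_\tau(\mathcal F)-p_\tau(H_{L^2}),
$$
*with $p_\tau(H_{L^2})$ omitted for odd $n$. If the fibre is of determinant class, the torsion integral of [AGS] also converges and differs from $\mathcal T$ by a constant.*

Here $H_{L^2}$ is the reduced fibrewise $L^2$-cohomology. The forms $\operatorname{ch}^\circ_\tau$ and $p_\tau$ are the Kamber–Tondeur and duality characteristic forms of [AGS, §3]. The form $e$ is the Euler form, and $\mathbb L$ is the $L$-form, normalized as in the families index theorem.

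Now fix a flat bundle $F\to E$ of finite rank with a metric, and with a duality structure in the case of $\eta$. Let $\mathcal U\to E$ range over flat *unitary* bundles of finitely generated Hilbert modules, with traces normalized so that $\dim_\tau\mathcal U=1$. We write:

* $\Theta(\mathcal U)$ for either $\mathcal T$ or $\eta$ with coefficients in $F\otimes\mathcal U$;
* $\chi_{\mathcal U}(\gamma)$ for the trace of the holonomy along $\gamma\in\pi_1Z$;
* $\beta(\mathcal U)=\operatorname{Tr}P$ for the total $L^2$-Betti number of $(Z,F\otimes\mathcal U)$.

**Theorem C.**

1. *On compact sets, each $C^\ell$-norm of $\Theta(\mathcal U)$ is bounded independently of $\mathcal A$ and $\mathcal U$.*
2. *If $\chi_{\mathcal U_i}\to\chi_{\mathcal U}$ pointwise and $\beta(\mathcal U_i)\to\beta(\mathcal U)$, then $\Theta(\mathcal U_i)\to\Theta(\mathcal U)$ in $C^\infty$.*
3. *Let $\widetilde E\to E$ be a normal $\Gamma$-cover, and let $\Gamma_i$ be nested normal subgroups of finite index with trivial intersection. The forms $\mathcal T$ and $\eta$ of $\widetilde E/\Gamma_i\to B$ with coefficients in $F$, divided by $[\Gamma:\Gamma_i]$, converge in $C^\infty$ to the $L^2$-forms of $\widetilde E$.*

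The degree-zero normalization in (3) is necessary. On a circle with unitary holonomy $w$, the torsion is a multiple of $\tau(\log|1-w|)$, which can diverge. For a suitable scalar $w$ with Liouville argument, the normalized torsions $2^{-i}\log|1-w^{2^i}|$ of the covers are unbounded.

Finally, let $\mathcal V$ be a Riemannian foliation of a closed manifold $M$, with conormal bundle $\nu^*$. Let $F\to M$ be flat of finite rank. The formulas above, applied in foliation charts, define $\mathbb X_t$ with $\Lambda\nu^*$ in place of $\Lambda T^*B$. We let it act on the holonomy covers, or on the universal covers, of the leaves. For a leafwise smoothing operator $A$, let $\operatorname{diag}A$ be its kernel on the diagonal, a section over $M$. Define $\mu$ using the trace $\int_M\operatorname{tr}\operatorname{diag}A$ given by the transverse Riemannian volume.

**Theorem D.** *Both estimates of Theorem A hold with $\|A\|_{\ell,1}$ replaced by $\|\operatorname{diag}A\|_{C^\ell(M)}$. If the leaves are oriented and even-dimensional, the untwisted higher harmonic signature of [BH2] satisfies*
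$$\sigma(\mathcal V)=\Big[\int_{\mathcal V}\mathbb L(T\mathcal V)\Big]$$
*in Haefliger cohomology.*

**Sources of the method.** Inequality (2) is a version of the observation behind the Cheeger–Gromov bound. Resolvents of $\mathbb X_t$ are used in [BL, BG]. The fact that changing the metric only conjugates $d^*$ underlies the derivative estimates in [AK, SS] and the uniform resolvent estimates in [AKM]. Our main step is to isolate an ideal of integrably small operators that is stable under differentiation, and to compute modulo that ideal.

## 2. The abstract estimate

Let $H=\bigoplus_{j=0}^nH_j$ be a graded Hilbert space. Let $\mathcal M$ be a von Neumann algebra on $H$ that contains the degree operator $N$ and has a faithful normal semifinite trace $\operatorname{Tr}$. Let $d$ be a closed, densely defined operator of degree one, affiliated with $\mathcal M$, with $\operatorname{im}d\subset\ker d$.

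Let $U$ be a closed Euclidean ball centred at $0$. For $b\in U$ let $G_b\in\mathcal M$ be positive, invertible and of degree zero, with $G_0=1$. The adjoint of $d$ for the scalar product $\langle G_b\cdot,\cdot\rangle$ is $d_b^*=G_b^{-1}d_0^*G_b$. The operator $D_b=\frac12(d_b^*-d)$ is skew-adjoint for this scalar product. We assume:

* **(H1)** $W=\operatorname{dom}D_b$ is independent of $b$. The operators $G_b^{\pm1}$ preserve $W$ and are smooth in $b$ in the operator norms of $H$ and of $W$, where $W$ has the graph norm of $D_0$.
* **(H2)** $(1-D_0)^{-1}\in L^k(\mathcal M)$ for some integer $k\ge1$.

Let $\Lambda$ be an exterior algebra on $m$ generators, and let $R_0,R_1:U\to\Lambda^{>0}\hat\otimes\mathcal M$ be smooth. Put $R(t)=R_0+t^{-1/2}R_1$ and $\mathbb X_t=\sqrt tD+R(t)$. Define $P,P_t,\mu,\kappa,\rho$ as before. Then
$$\mu([0,1])\le2^{k/2}\|(1-D_0)^{-1}\|_k^k. \tag{4}$$

Besides the operator norm $\|\cdot\|$ and the Schatten norms $\|\cdot\|_p$, we use
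$$\|A\|_+=\inf\{\|A'\|_1+\|A''\|:A=A'+A''\}.$$
It satisfies $\|A\|_+\le\|A\|$ and
$$
\|A_1AA_2\|_+\le\|A_1\|\,\|A\|_+\|A_2\|,\qquad
\|AA_1\|_1,\ \|A_1A\|_1\le\|A\|_+\max(\|A_1\|,\|A_1\|_1).
$$
Norms on $\Lambda\hat\otimes\mathcal M$ are sums of the norms of coefficients. The signs in graded products amount to conjugation by $(-1)^N$ and do not affect estimates.

Consider families $A(b,t)\in\Lambda\hat\otimes\mathcal M$, for $t\ge1$, that are norm-smooth in $b$. Below, "derivatives" means $b$-derivatives of all orders, including zero, and bounds are uniform in $b$ and $t$. Define:

* $\mathscr B$: the families whose derivatives are bounded in $\|\cdot\|$;
* $\mathscr B_1\subset\mathscr B$: those that are also smooth in $\|\cdot\|_1$, with derivatives bounded in $\|\cdot\|_1$;
* $\mathscr N\subset\mathscr B$: those whose derivatives are $O(\kappa(t))$ in $\|\cdot\|_+$;
* $\mathscr N_1\subset\mathscr B_1$: those whose derivatives are $O(\kappa(t))$ in $\|\cdot\|_1$.

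By the Leibniz rule, the last three are two-sided ideals in the algebra $\mathscr B$, and
$$\mathscr N\mathscr B_1+\mathscr B_1\mathscr N\subset\mathscr N_1. \tag{5}$$

**Theorem 2.1.** *Let $f\in\mathcal E$ and $V=\frac{\sqrt t}2(d+d^*)f(\mathbb X_t)$.*

1. *The families $f(\mathbb X_t)$ and $V$ lie in $\mathscr B_1$. For $0<t\le1$, all their derivatives are $O(t^{-(k+m)/2})$ in trace norm.*
2. *$f(\mathbb X_t)-P_tf(R_0P_t)\in\mathscr N_1$.*
3. *$V-[V,P_t]\in\mathscr N_1$.*
4. *$P\in\mathscr B_1$, and all derivatives of $f(\mathbb X_t)-Pf(R_0P)$ are $O(\rho(t))$ in trace norm.*

*The constants depend only on $f,k,m,U$, the order of differentiation, a bound for $\|(1-D_0)^{-1}\|_k$, and bounds in the operator norm of $H$ for the derivatives of $G^{\pm1},R_0,R_1$.*

**Proof.**

*Step 1: differential identities.* Put $a=\frac{\sqrt t}2d$, $a^*=\frac{\sqrt t}2d_b^*$ and $Y=a^*-a=\sqrt tD$. Define
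$$
L=(1-Y^2)^{-1},\qquad u=aL,\qquad v=a^*L,\qquad \Pi_+=aa^*L,\qquad \Pi_-=a^*aL.
$$
These five operators are contractions for the $b$-th scalar product, so they are uniformly bounded. The operator $L$ commutes with $a$ and $a^*$, and
$$L+\Pi_++\Pi_-=1,\qquad r:=(1-Y)^{-1}=L+v-u.$$

By (H1), $1-Y:W\to H$ is a family of isomorphisms, smooth in $(b,t)$. Hence $r:H\to W$ is smooth. So are its components $L,-u,v$, which have degrees $0,1,-1$.

Let $\partial$ be a coordinate derivative and $Q=G^{-1}\partial G$. On $W$ we have $\partial a=0$ and $\partial a^*=a^*Q-Qa^*$. Also $a^*r=v-\Pi_-$, and $ra^*=v-\Pi_+$ on $W$. Therefore
$$\partial r=r(a^*Q-Qa^*)r=(v-\Pi_+)Qr-rQ(v-\Pi_-). \tag{6}$$
Separate the degrees in (6), and use $\Pi_+=av$ and $a\Pi_+=0$ for the last line:
$$
\begin{aligned}
\partial u&=uQ\Pi_--\Pi_+Qu,\\
\partial v&=vQ(L+\Pi_-)-(L+\Pi_+)Qv,\\
\partial L&=uQv-vQu+LQ\Pi_--\Pi_+QL,\\
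\partial\Pi_+&=\Pi_+Q(L+\Pi_-)-uQv.
\end{aligned}\tag{7}
$$
By induction, all derivatives of $L,u,v,\Pi_\pm$ are bounded, uniformly for all $t>0$.

Every term of $\partial u$ contains a factor $u$, and every term of $\partial v$ contains a factor $v$. Thus $\|\partial^\alpha u\|_+\le C_\alpha\|u\|_+$. Gronwall's inequality along radii gives $\|u(b,t)\|_+\le C\|u(0,t)\|_+$. The same holds for $v$.

At $b=0$, split $YL$ according to whether $|D|\le1$ or $|D|>1$. Use the trace norm on the first part and the operator norm on the second. This gives $\|YL\|_+\le\kappa(t)$. The homogeneous components of $YL=v-u$ obey the same bound, since they are Fourier coefficients of $s\mapsto e^{isN}YLe^{-isN}$. Hence
$$u,\ v,\ YL\in\mathscr N. \tag{8}$$

The factorization $r=(1-D_0)^{-1}\cdot(1-D_0)r$ shows that $r$ is smooth in $L^k$. Both terms in (6) contain $r$, so the same argument gives
$$\|\partial^\alpha r\|_k\le C_\alpha\max(1,t^{-1/2})\,\|(1-D_0)^{-1}\|_k\qquad(t>0). \tag{9}$$

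*Step 2: computation modulo $\mathscr N$.* For $\operatorname{Re}z=\pm1$ put $r_z=(z-Y)^{-1}$, which is uniformly bounded. We have
$$r_z=r\,(1+(z-1)r)^{-1},\qquad(1+(z-1)r)^{-1}=1+(1-z)r_z.$$
The inverse thus has norm $O(|z|)$. Differentiating the first formula shows that $r_z\in\mathscr B$, with each bound polynomial in $|z|$. The identity of rational functions of $Y$
$$r_z-z^{-1}L=(z^{-1}r_z+1-zr_z)\,YL$$
and (8) give $r_z\equiv z^{-1}L$ modulo $\mathscr N$. Also $R(t)\equiv R_0$, because $t^{-1/2}\le\kappa(t)$. Since $\Lambda^{>0}$ is nilpotent,
$$
(z-\mathbb X_t)^{-1}=\sum_{j=0}^mr_z(R(t)r_z)^j\equiv\sum_{j=0}^mz^{-j-1}L(R_0L)^j\pmod{\mathscr N}. \tag{10}
$$
All bounds are again polynomial in $|z|$.

The holomorphic functional calculus reads
$$f(\mathbb X_t)=\frac1{2\pi i}\int_{\partial\{|\operatorname{Re}z|<1\}}f(z)(z-\mathbb X_t)^{-1}dz.$$
It is multiplicative. For $f=e^{cz^2}$ it gives the usual heat operator, by uniqueness for the heat equation. As $f$ has Gaussian decay on the contour, we may integrate (10). We obtain $f(\mathbb X_t)\in\mathscr B$ and $f(\mathbb X_t)\equiv Lf(R_0L)$.

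Applying this with $R_0=R_1=0$ gives $f(Y)\equiv f(0)L$, and in particular $P_t\equiv L$. Therefore
$$f(\mathbb X_t)\equiv M_f:=P_tf(R_0P_t)\pmod{\mathscr N}. \tag{11}$$

*Step 3: proof of part 1.* By (10), $(1-\mathbb X_t)^{-1}\in r\mathscr B$. Hölder's inequality and (9) give $(1-\mathbb X_t)^{-k}\in\mathscr B_1$. Moreover,
$$(a+a^*)r=u+v+\Pi_+-\Pi_-\in\mathscr B.$$
Hence $(1-\mathbb X_t)^{-k-1}$ and $(a+a^*)(1-\mathbb X_t)^{-k-1}$ lie in $\mathscr B_1$. Now write $f(\mathbb X_t)=(1-\mathbb X_t)^{-k-1}g(\mathbb X_t)$, with $g=(1-z)^{k+1}f\in\mathcal E$.

For $t\le1$ the same argument applies. Negative powers of $t$ come only from the $k$ uses of (9) and from at most $m$ factors $t^{-1/2}R_1$.

*Step 4: proof of parts 2 and 3.* By linearity we may assume $f=f_1f_2$ with $f_1,f_2\in\mathcal E$. Step 3 with $R_0=R_1=0$ shows that $P_t\in\mathscr B_1$, so $M_{f_1}\in\mathscr B_1$. By (5) and (11),
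$$
f(\mathbb X_t)-M_{f_1}M_{f_2}=(f_1(\mathbb X_t)-M_{f_1})f_2(\mathbb X_t)+M_{f_1}(f_2(\mathbb X_t)-M_{f_2})\in\mathscr N_1.
$$
Similarly,
$$P_t^2-P_t=e^{Y^2/2}\big(e^{3Y^2/2}-e^{Y^2/2}\big)\in\mathscr B_1\mathscr N\subset\mathscr N_1. \tag{12}$$
Multiplying the Taylor series and using (12) gives $M_{f_1}M_{f_2}-M_f\in\mathscr N_1$. This proves part 2.

For part 3, write $V-[V,P_t]=V(1-P_t)+P_tV$. By (11) and (12), $f_2(\mathbb X_t)(1-P_t)\in\mathscr N$. Hence
$$V(1-P_t)=(a+a^*)f_1(\mathbb X_t)\cdot f_2(\mathbb X_t)(1-P_t)\in\mathscr B_1\mathscr N.$$
By (8),
$$P_tV=(u+v)\cdot(1-Y^2)e^{Y^2}f(\mathbb X_t)\in\mathscr N\mathscr B_1.$$
Part 3 follows from (5).

*Step 5: proof of part 4.* Part 2 with $R_0=R_1=0$ gives $t\partial_tP_t=Y^2e^{Y^2}\in\mathscr N_1$. Integrating, $\|P_t-P_s\|_{\ell,1}\le C_\ell\rho(t)$ for $s\ge t$. For each $b$, $P_s\to P$ in trace norm by dominated convergence. So $P$ is smooth in trace norm, and $\|P_t-P\|_{\ell,1}\le C_\ell\rho(t)$.

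Operator-norm balls are closed under $L^1$-convergence. The uniform operator-norm bounds on the derivatives and Taylor remainders of $P_t$ therefore pass to $P$, so $P\in\mathscr B_1$. Now replace the factors $P_t$ in $M_f$ by $P$, one at a time. Part 4 follows from part 2 and $\kappa\le\rho$. ∎

## 3. Proofs of Theorems A and B

### 3.1 Theorem A

Identify $E|_U$ with $U\times Z$. Radial parallel transport identifies $\mathcal F$, as a flat bundle, with the pullback of $\mathcal F|_Z$. Take $H=L^2\Omega^\bullet(Z;\mathcal F)$, and let $\mathcal M$ be its algebra of bounded $\mathcal A$-linear operators. Then $d$ is independent of $b$, while $G_b,R_0,R_1,S,J$ are smooth families of bundle endomorphisms.

By elliptic regularity for Hilbert module bundles [BFKM, §2], $\operatorname{dom}D_b$ is the Sobolev space $H^1$. This gives (H1).

For (H2), use a finite partition of unity on $Z$ and local flat trivializations of $\mathcal F$. The inclusion $H^1\to L^2$ then factors through finitely many copies of
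$$H^1\Omega^\bullet(Z)\otimes\mathcal F_x\longrightarrow L^2\Omega^\bullet(Z)\otimes\mathcal F_x. \tag{13}$$
This map has finite Schatten $(n+1)$-norm, by Weyl's law and $\dim_\tau\mathcal F_x<\infty$. So (H2) holds with $k=n+1$, and Theorem A follows from Theorem 2.1. ∎

### 3.2 Input from local index theory

We use the following standard facts from [BL, §III], [Lo, §3] and [BC], in the $L^2$-form used in [AGS, §§3, 5, 6]. They involve no hypothesis on the spectrum. First,
$$t\partial_t\varphi(t)=d_B\varphi^\wedge(t),\qquad\partial_tp(t)=-d_B\eta(t). \tag{14}$$
Second, as $t\to0$, the forms $\varphi(t)$ and $p(t)$ converge to the two fibre integrals in Theorem B. Third, locally uniformly on $B$,
$$\varphi^\wedge(t)=\text{constant}+O(\sqrt t),\qquad t\eta(t)=O(\sqrt t)\qquad(t\to0). \tag{15}$$

### 3.3 Theorem B

*Small time.* By Theorem 2.1(1), each $C^j$-norm of $\varphi^\wedge(t)$ and $t\eta(t)$ is $O(t^{-K})$, with $K$ independent of $j$. Combine (15) with the interpolation inequality
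$$\|w\|_{C^\ell}\le C\|w\|_{C^0}^{1-\ell/j}\|w\|_{C^j}^{\ell/j}.$$
Taking $j$ large gives
$$\|\varphi^\wedge(t)-\varphi_0^\wedge(t)\|_{C^\ell(U)}+\|t\eta(t)\|_{C^\ell(U)}\le Ct^{1/4}\qquad(t\le1). \tag{16}$$

*Large time: eta.* Take $f=e^{z^2}$ in Theorem 2.1. We have
$$t\dot{\mathbb A}_te^{-\mathbb A_t^2}=\tfrac12V-\tfrac12t^{-1/2}Se^{\mathbb X_t^2}.$$
Parts 1 and 3 of that theorem give
$$t\dot{\mathbb A}_te^{-\mathbb A_t^2}-\tfrac12[V,P_t]\in\mathscr N_1. \tag{17}$$
Since $P_t$ is even and commutes with $J$, we have $\operatorname{Tr}_J[V,P_t]=0$. Hence $\|t\eta(t)\|_{C^\ell(U)}\le C\kappa(t)$.

*Large time: torsion in positive degrees.* Put $\Omega=P_tR_0P_t$. The function $h'$ is even. By Theorem 2.1(2) and (12), the positive-degree part of $h'(\mathbb X_t)$ is, modulo $\mathscr N_1$, a linear combination of the powers $\Omega^{2j}$ with $j\ge1$. The element $\Omega$ is odd and commutes with $N$. Thus
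$$N\Omega^{2j}=\tfrac12[\Omega,N\Omega^{2j-1}]$$
is a supercommutator and has supertrace zero. So the positive-degree part of $\varphi^\wedge(t)$ is $O(\kappa(t))$ in $C^\ell(U)$.

*Large time: torsion in degree zero.* By cyclicity, the degree-one part of $\varphi(t)$ is $\operatorname{Str}(R_0h'(Y))$. By (14),
$$d_B\varphi^\wedge(t)^{[0]}=\tfrac12\operatorname{Str}\big(R_0Yh''(Y)\big).$$
The function $zh''(z)$ vanishes at $0$, so $Yh''(Y)\in\mathscr N_1$ by Theorem 2.1(2). Join $U$ to $b_0$ by a finite chain of balls and integrate. This bounds the $C^\ell(U)$-norm of $\varphi^\wedge(t)^{[0]}-\varphi_0^\wedge(t)$ by a constant times the sum of the functions $\kappa$ of these balls.

*Conclusion.* These estimates, with (2) and (16), prove absolute convergence of (3) in every $C^\ell$-norm.

The limits of $\varphi(t)$ and $p(t)$ at infinity are given by Theorem A. They are identified with $\operatorname{ch}^\circ_\tau(H_{L^2})$ and, for even $n$, with $p_\tau(H_{L^2})$ in [AGS, §5]. For odd $n$ the limit of $p(t)$ is zero, since $J$ changes the parity of the degree while $P$ and $R_0$ preserve it. Integrating (14) gives both transgression formulas.

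Finally, on the fibre over $b_0$,
$$\big|\varphi_0^\wedge(t)-\tfrac12\operatorname{Str}(NP)\big|\le C(\theta(t)+\kappa(t))\qquad(t\ge1).$$
The integrand in [AGS] differs from ours by a function of $t$ alone. By this estimate and (15), that function is integrable when the fibre is of determinant class. ∎

## 4. Proof of Theorem C

For $\mathcal F=F\otimes\mathcal U$, the endomorphisms $G_b,R_0,R_1,S,J$ are those for $F$, tensored with the identity. The flat trivializations of $\mathcal U$ in (13) can be chosen unitary. The constant in the elliptic estimate is independent of $\mathcal U$, because $\mathcal U$ contributes no term to the Weitzenböck formula.

Thus $\|(1-D_0)^{-1}\|_k$ is bounded independently of $\mathcal U$. So are $\mu([0,1])$, by (4), and all constants in Theorem 2.1 and in the large-time estimates of §3.3.

For bounded times we use the finite propagation method of [CGT]. Let $w_{\mathcal U}(t,b)$ be a coefficient of $\varphi^\wedge(t)$, a coefficient of $t\eta(t)$, or $\operatorname{Tr}P_t$. Let $\delta>0$ be smaller than the injectivity radii of the fibres over $U$.

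**Lemma 4.1.** *There are constants $C,K$, independent of $\mathcal U$, such that for $t>0$, $b\in U$ and $q\ge1$,*
$$\Big|w_{\mathcal U}(t,b)-\sum_{\gamma\in\pi_1Z}c_\gamma(t,b,q)\chi_{\mathcal U}(\gamma)\Big|\le C(1+t^{-K})e^{-q}.$$
*The coefficients $c_\gamma$ are independent of $\mathcal U$, and finitely many are nonzero. If $q\sqrt t\le\delta$, only $\gamma=1$ occurs.*

**Proof.** The group $e^{s\mathbb X_t}$, $s\in\mathbb R$, is a finite Dyson series in the unitary group $e^{sY}$ and the bundle endomorphism $R(t)$. Its norm is at most $C(1+|s|)^m(1+t^{-m/2})$, and its propagation is at most $|s|\sqrt t$. For $f=e^{z^2}$ or $f=h'$ we have
$$f(\mathbb X_t)=\int_{\mathbb R}\hat f(s)e^{s\mathbb X_t}ds,$$
where $\hat f$ is a polynomial times a Gaussian. Choose $\zeta\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and split the integral using $\zeta(s/q)$.

By integration by parts, the outer part equals
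$$(1-\mathbb X_t)^{-k-1}\int_{\mathbb R}(1+\partial_s)^{k+1}\big[(1-\zeta(s/q))\hat f(s)\big]\,e^{s\mathbb X_t}ds.$$
The integral has operator norm at most $C(1+t^{-m/2})e^{-q}$. Step 3 of §2 bounds the trace norm of the prefactor, also after multiplication by $a+a^*$. This gives the error term.

The inner part has propagation at most $q\sqrt t$. It is smoothing, by the same integration by parts and elliptic regularity. On the universal cover $\widetilde Z$ the bundle $\mathcal U$ is trivial. By uniqueness for the wave equation, the kernel of the inner part is therefore a finite sum over deck transformations $\gamma$. Each term is a translate of the corresponding kernel for $F$ on $\widetilde Z$, tensored with the holonomy of $\gamma$ in $\mathcal U$.

Integrating the relevant pointwise trace over a fundamental domain gives the stated sum. If $q\sqrt t\le\delta$, only the identity contributes near the diagonal. ∎

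*Proof of part 1.* Take $q=\delta t^{-1/2}$ for small $t$, and compare $\mathcal U$ with the trivial line bundle. Since $\chi_{\mathcal U}(1)=1$, the lemma gives $|w_{\mathcal U}-w_{\mathbb C}|\le Ct$. So (15), and hence (16), hold uniformly in $\mathcal U$. The integrals over $[1,\infty)$ are uniformly bounded by (2) and (4).

*Proof of part 2.* Both hypotheses hold on every fibre, since $B$ is connected. In Lemma 4.1 let first $i\to\infty$ and then $q\to\infty$. This gives $w_{\mathcal U_i}(t,b)\to w_{\mathcal U}(t,b)$. By the uniform bounds and dominated convergence, the integrals over $(0,T]$ converge pointwise on $B$ for each $T$.

The integrals over $[T,\infty)$ are bounded by $C\rho_i(T)$, summed over finitely many fibres. Here the subscript $i$ refers to $\mathcal U_i$. For $s\ge1$ we have $\mu_i((0,s^{-1/2}])\le e\,\theta_i(s)$. Using $\operatorname{arccot}x\le\min(\pi/2,1/x)$, we get
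$$\rho_i(T)\le2T^{-1/2}+\pi e\,\theta_i(s)+2(s/T)^{1/2}\mu_i([0,1]).$$
Heat traces converge by the lemma, and Betti numbers converge by hypothesis. Hence $\theta_i(s)\to\theta(s)$, and
$$\limsup_{T\to\infty}\ \limsup_{i\to\infty}\rho_i(T)\le\pi e\,\theta(s).$$
The right side tends to $0$ as $s\to\infty$. Thus $\Theta(\mathcal U_i)\to\Theta(\mathcal U)$ pointwise. Part 1 and the Arzelà–Ascoli theorem give convergence in $C^\infty$.

*Proof of part 3.* Take $\mathcal U_i=\widetilde E\times_\Gamma\ell^2(\Gamma/\Gamma_i)$ with the normalized trace, and $\mathcal U=\widetilde E\times_\Gamma\ell^2\Gamma$. Their characters are the pullbacks to $\pi_1Z$ of the indicator functions of $\Gamma_i$ and of $\{1\}$. These converge pointwise.

By the $L^2$-de Rham theorem [Sh], the Betti numbers are computed from a triangulation of $Z$, by one finite complex of matrices over $\mathbb C\Gamma$. For any such matrix, the normalized kernel dimensions over $\Gamma/\Gamma_i$ converge to the von Neumann kernel dimension over $\Gamma$. This is Lück's theorem [Lü] for rational coefficients and Jaikin-Zapirain's theorem [JZ] for complex coefficients. So part 2 applies. ∎

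## 5. Proof of Theorem D

### 5.1 The kernel estimates

Let $\widehat M\to M$ be the transverse orthonormal frame bundle with its lifted foliation [Mo]. Its leaves are the holonomy covers of the leaves of $\mathcal V$, and it is transversely parallelizable. So there are finitely many vector fields $\xi_i$ that span $T\widehat M$ and whose flows preserve the foliation.

The pullback of $\nu^*$ has a tautological frame, parallel along the leaves. Thus $\mathbb X_t$ lifts to an operator with coefficients in a fixed exterior algebra $\Lambda$. The diagonals in question pull back to $\widehat M$, and $\mu$ changes only by a constant factor. It therefore suffices to work on $\widehat M$.

Let $H$ be the direct integral, over $x\in\widehat M$, of the $F$-valued $L^2$-forms on the leaf through $x$, or on its universal cover. Let $\mathcal M$ be the von Neumann algebra of bounded measurable equivariant families of operators. The invariant transverse volume defines a faithful normal semifinite trace on $\mathcal M$ [Co]. On the smoothing operators considered here it equals $\int_{\widehat M}\operatorname{tr}\operatorname{diag}A$. Testing against bounded measurable bundle endomorphisms shows that
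$$\|\operatorname{diag}A\|_{L^1(\widehat M)}\le C\|A\|_1. \tag{18}$$

For $b$ in a ball $U$, let $\psi_b$ be the time-one flow of $\sum b_i\xi_i$. Parallel transport along the flow lifts $\psi_b$ to an automorphism of the flat bundle $F$. Hence $\psi_b^*$ commutes with the leafwise differential $d$. Pulling back the metrics and the coefficients of $R_0,R_1$ by $\psi_b$ produces data as in §2.

The leaves have uniformly bounded geometry. So the domain of $D_b$ is the leafwise Sobolev space $H^1$, which gives (H1). Also $(1-D_0^2)^{-j}$ has a uniformly bounded kernel for large $j$, which gives (H2).

Let $A(b,t)$ be one of the remainders in Theorem 2.1. Regard diagonals as taking values in leafwise densities. By naturality,
$$\operatorname{diag}A(b,t)=\psi_b^*\operatorname{diag}A(0,t).$$
The $b$-derivatives of the right side at $0$ are the symmetrized iterated Lie derivatives along the $\xi_i$, taken as distributions. The $\xi_i$ span the tangent bundle. By induction on the order, these derivatives control all derivatives on $\widehat M$. With (18) we get
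$$\|\operatorname{diag}A(0,t)\|_{W^{j,1}(\widehat M)}\le C_j\|A(\cdot,t)\|_{j,1}.$$
Sobolev embedding now gives the required $C^\ell$-estimates, up to modification on a null set.

No modification is needed. For finite $t$ the heat kernels are smooth [He]. For the limit, write $P_tf(R_0P_t)=P_1A_tP_1$, where $A_t$ is bounded and converges strongly on every leaf. Since $P_1$ is smoothing, the diagonal converges at every point to $\operatorname{diag}(Pf(R_0P))$. This section is therefore the $C^\infty$-limit.

### 5.2 The harmonic signature

Take $F$ trivial. Define $p(t)$ and $\eta(t)$ using the Haefliger trace $A\mapsto\int_{\mathcal V}\operatorname{tr}\operatorname{diag}A$. Up to rescaling $t$, $\mathbb A_t$ is the Bismut superconnection of the signature operator [BL, Remark 3.10]. We use the following known facts.

* The Haefliger trace is a graded trace on products of heat operators and leafwise differential operators. One has $\partial_tp(t)=-d_H\eta(t)$, where $d_H$ is the Haefliger differential, and $[p(t)]=[\int_{\mathcal V}\mathbb L(T\mathcal V)]$ [He, HL, BH1].
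* The projection $P$ is transversely smooth. The class $\sigma(\mathcal V)$ is the Chern character of the $J$-graded bundle $\ker D$, and can be computed from any connection on it [BH2, §§4, 5, 10].

By (17), $t\eta(t)$ is the normalized Haefliger $J$-trace of an element of $\mathscr N_1$ to which §5.1 applies. Hence $\eta(t)=\int_{\mathcal V}\omega_t$, with $t\omega_t=O(\kappa(t))$ in every $C^\ell(M)$. By (2), $\omega=\int_1^\infty\omega_t\,dt$ is a smooth form on $M$. Therefore
$$p(1)-\Phi\operatorname{Tr}_J\big(Pe^{(R_0P)^2}\big)=d_H\int_{\mathcal V}\omega. \tag{19}$$

It remains to identify the second term. Flatness of $d+\nabla+\iota_T$ gives $[\nabla,d]=0$ and $\nabla^2=-[d,\iota_T]$. In particular $P\nabla^2P=0$.

Differentiating $dP=0$ and $P^2=P$ shows that $[\nabla,P]P$ has range in $\ker d\cap\ker P=\overline{\operatorname{im}d}$. Differentiating $Pd=0$ shows that $[\nabla,P]$ vanishes on that space. Thus
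$$(P\nabla P)^2=P\nabla^2P+P[\nabla,P]^2P=0.$$
In the same way $(P\nabla^*P)^2=0$. So the connection $P\nabla^uP$, which commutes with $J$, has curvature $-(PR_0P)^2$. The second term in (19) is its Chern character form, and therefore represents $\sigma(\mathcal V)$. ∎
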